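\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue,urlcolor=red]{hyperref}

\newenvironment{reminder}[1]{\smallskip\noindent{\bf Reminder of #1. }\em}{\smallskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}{Hypothesis}

\def\eps{\varepsilon}
\def\TC{{\sf TC}}
\def\ACC{{\sf ACC}}
\def\AC{{\sf AC}}
\def\CC{{\sf CC}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\SYM{\text{SYM}}
\def\AND{\text{AND}}
\def\MOD{\text{MOD}}
\def\MAJ{\text{MAJ}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\tdeg}{tdeg}
\DeclareMathOperator{\cut}{Cut}

\title{Smaller Torus Polynomials for Majority,\\ and Smaller Modular Circuits for Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

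\begin{document}
\maketitle

\begin{abstract}
How much is gained by counting modulo several primes at once? Chapman and Williams showed that this suffices to compute every symmetric function in depth three and subexponential size. They asked whether formulas benefit as well, and they identified the cost of simulating $\TC^0$ by $\SYM\circ\AND$ circuits as the obstacle to further progress. We prove three upper bounds.

First, every symmetric function on $n$ bits can be approximated within $\eps$, on every input, by a real polynomial modulo $1$ of degree $O(n^{1/3}\log^{3/2}(n/\eps))$. This disproves the conjecture that MAJORITY needs degree $\Omega(\sqrt{n/\log n})$, which was proposed as a route to $\ACC^0$ lower bounds [Bhrushundi Hosseini Lovett Rao 2019].

Second, for every $c\ge 2$, depth-$c$ $\TC^0$ circuits with $\tilde O(n)$ gates of fan-in $\tilde O(n)$ have $\SYM\circ\AND$ circuits of size $\exp(\tilde O(n^{1-(8/3)2^{-c}}))$. To our knowledge, no simulation of size $2^{o(n)}$ was known for any $c\ge3$.

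Third, formulas of size $s$ over any fixed finite basis, and constant-width branching programs of length $s$, have depth-three $\MOD_{30}$ circuits of size $\exp(O(s^{1/2-\delta}))$ for a constant $\delta>0$. This improves the classical bound $2^{O(\sqrt s)}$ [Nepomnja\v{s}\v{c}i\u{\i} 1970], which is optimal for depth-three $\AC^0$.
\end{abstract}

\section{Introduction}

A $\MOD_m$ gate tests whether the number of ones among its inputs is a multiple of $m$. Constant-depth circuits made of such gates ($\CC^0$ circuits), possibly together with AND and OR gates ($\ACC^0$ circuits), are well understood when $m$ is a prime power~\cite{Raz87,Smo87}. For other $m$, superpolynomial lower bounds are known only for functions in large classes such as $\mathsf{NEXP}$~\cite{Wil14}, and it is open whether MAJORITY is in $\ACC^0$. The main structural tool is that $\ACC^0$ has quasipolynomial-size $\SYM\circ\AND$ circuits~\cite{BT94,CP19}, that is, symmetric functions of ANDs of literals.

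Chapman and Williams~\cite{CW22} offered one reason for the slow progress: these circuits are stronger than they look. For every $\eps>0$, they computed all symmetric functions with depth-three $\CC^0$ circuits of size $2^{O(n^\eps)}$. They left two main questions. One is whether modular gates also help to simulate formulas and space-bounded computation. The other concerns the following hypothesis, under which their size-depth tradeoffs are nearly optimal.

\begin{hypothesis}[The $\SYM\circ\AND$ Hypothesis~\cite{CW22}]\label{hyp}
For some constants $c,k>1$, there are functions on $n$ bits which have depth-$c$ $\TC^0$ circuits with $\tilde O(n)$ gates of fan-in $\tilde O(n)$, but have no $\SYM\circ\AND$ circuits of size $\exp(O(n^{1/k}))$.
\end{hypothesis}

We make progress on both questions, and along the way we disprove a conjecture about MAJORITY.

\paragraph{Smaller Torus Polynomials.}
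A \emph{torus polynomial} is a real polynomial whose values are read modulo $1$. For $u:\{0,1\}^n\to\R$, let $\tdeg_\eps(u)$ be the least degree of a real polynomial $P$ such that $P(x)-u(x)$ is within $\eps$ of an integer for every $x\in\{0,1\}^n$. Bhrushundi, Hosseini, Lovett and Rao~\cite{BHLR19} proved that $\tdeg_\eps(f/2)$ is polylogarithmic for every $f\in\ACC^0$ and inverse-polynomial $\eps$. To separate MAJORITY from $\ACC^0$, they conjectured that
\[\tdeg_{1/(20n)}(\MAJ_n/2)=\Omega\big(\sqrt{n/\log n}\big)\]
\cite[Conjecture 5]{BHLR19}, and they proved this bound for symmetric polynomials. Their program has been pursued in several recent papers~\cite{KV26,Wes26,OM26}. The conjectured exponent is a natural one, since over every fixed field the probabilistic degree of MAJORITY is $\Theta(\sqrt n)$~\cite{Raz87,Smo93,AW15}. Nevertheless, the conjecture is false.

\begin{theorem}\label{thm:torus}
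For all $n\ge2$, $0<\eps<1/2$ and $f:\{0,\ldots,n\}\to\R$, the function $x\mapsto f(x_1+\cdots+x_n)$ has an $\eps$-approximating torus polynomial of degree $O(n^{1/3}\log^{3/2}(n/\eps))$.
\end{theorem}

Three resources each contribute a factor of about $n^{1/3}$. We locate the Hamming weight within one of $n^{1/3}$ windows, we count modulo a prime of size $n^{1/3}$, and we \emph{add} the results for $n^{1/3}$ different primes. Addition does not increase degree, and the coefficients stay small because they matter only modulo $1$.

Alman, Chan and Williams~\cite{ACW16} also used windows to reach exponent $1/3$, for probabilistic polynomials that represent MAJORITY by their sign; inside a window they use Chebyshev polynomials. Our conversion of sums of characters into torus polynomials is that of Osaki and Mori~\cite{OM26}.

By adding up our polynomials, one sees that the XOR of $k$ majorities on $\ell$ bits each has torus degree $\ell^{1/3}\cdot\text{polylog}(k\ell)$. Hence the recent correlation bound $(4d/\sqrt{\ell})^k$ for this function against degree-$d$ polynomials~\cite{CHLLTV26} does not extend to torus polynomials.

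\paragraph{SYM of AND Circuits for Every Depth.}
Replacing each threshold gate by a probabilistic polynomial~\cite{AW15} multiplies the degree by about $\sqrt n$ per layer. For the circuits in Hypothesis~\ref{hyp}, this gives $\SYM\circ\AND$ circuits of size $\exp(\tilde O(\sqrt n))$ in depth two, and nothing from depth three on. We show that a layer only needs to take the degree from $D$ to about $\sqrt{nD}$.

\begin{theorem}\label{thm:tc}
Let $C$ be a circuit of depth $c\ge2$, with at most $N$ inputs and gates in total, whose gates are symmetric functions of fan-in at most $N$. Then $C$ has an equivalent $\SYM\circ\AND$ circuit of size
\[\exp\big(O(N^{1-(8/3)2^{-c}}\log^{5/2}N)\big).\]
If linear threshold gates with arbitrary weights are also allowed, the size is $\exp(O(N^{1-2^{-c}}\log^2N))$.
\end{theorem}

The exponent of $N$ is $1/3$ in depth two, $2/3$ in depth three, and $5/6$ in depth four. In particular, Hypothesis~\ref{hyp} fails for each depth $c$ once $k$ is close enough to $1$.

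\paragraph{Smaller CC0 Circuits for Formulas.}
A \emph{formula over a finite alphabet $\Sigma$} is a binary tree. Each leaf applies a map $\{0,1\}\to\Sigma$ to an input bit, and each gate applies a map $\Sigma^2\to\Sigma$ to its children. The formula accepts if the value of the root lies in a given subset of $\Sigma$, and its size is its number of leaves. By letting $\Sigma$ hold tuples, this model covers Boolean formulas over any fixed finite basis and branching programs of constant width, with only a constant factor loss in size.

A formula of size $s$ has depth-three $\AC^0$ circuits of size $2^{O(\sqrt s)}$: guess $O(\sqrt s)$ intermediate values, and check each one by looking at $O(\sqrt s)$ input bits. The argument goes back to Nepomnja\v{s}\v{c}i\u{\i}~\cite{Nep70}, and PARITY shows that the bound is tight~\cite{Has86}. Chapman and Williams asked whether $\MOD_m$ gates can improve this simulation, even non-uniformly. They can, for formulas and for computations with constant space.

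\begin{theorem}\label{thm:formula}
For every finite $\Sigma$ there is a $\delta>0$ such that every formula of size $s$ over $\Sigma$ has an equivalent $\MOD_5\circ\MOD_6\circ\MOD_5$ circuit of size $\exp(O(s^{1/2-\delta}))$.
\end{theorem}

Since $\MOD_{30}$ gates simulate both $\MOD_5$ and $\MOD_6$ gates, this is a depth-three $\MOD_{30}$ circuit. The proof rests on the following bound, which we have not found in the literature.

\begin{theorem}\label{thm:pdeg}
For every finite $\Sigma$ there is a $\beta<1$ with the following property. For every formula $f$ of size $s$ over $\Sigma$ and every $0<\eta<1/2$, there is a random integer polynomial $P$ of degree $O(s^\beta\log(1/\eta))$ such that $\Pr[P(x)\ne f(x)]\le\eta$ for every $x$.
\end{theorem}

Every Boolean function agrees on most inputs with a polynomial of about half the full degree; see~\cite{AW17} for a well-known use of this fact. We apply it at every scale of the formula, so that the constant-factor savings compound. To obtain an exact circuit, we then use the polynomials of Barrington, Beigel and Rudich~\cite{BBR94} to \emph{certify} that the random polynomials have made no error.

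\paragraph{What remains open?}
We do not refute Hypothesis~\ref{hyp}, since it may still hold for a larger $k$. The constant $\delta$ in Theorem~\ref{thm:formula} is very small, and that theorem does not cover growing space. We do show that a refutation of the hypothesis would follow from lowering the exponent of a single gate to zero.

\begin{theorem}\label{thm:reduction}
Suppose that for every $\delta>0$ there is a $K$ such that $\tdeg_\eps(\theta\cdot\MAJ_n)\le Kn^\delta\log^K(1/\eps)$ for all $n\ge 1$, $\theta\in\R$ and $0<\eps<1/2$. Then Hypothesis~\ref{hyp} is false.
\end{theorem}

The proof is in Appendix~\ref{sec:reduction}.

\section{Preliminaries}

\paragraph{Notation.}
We write $|x|$ for the Hamming weight, $\one[\cdot]$ for an indicator, and $e(y)$ for $\exp(2\pi i y)$. Logarithms are base $2$ unless written $\ln$. Gates may read the constant $1$, and may read the same value several times. In threshold circuits, negations are free. The layers of a $G_1\circ G_2\circ G_3$ circuit are listed from the output down.

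Polynomials on $\{0,1\}^n$ are taken to be multilinear. Such a polynomial of degree $D$ has at most $(n+1)^D$ monomials, and it has integer coefficients if its values on $\{0,1\}^n$ are integers.

Four properties of torus approximations will be used often. Errors add when approximations are added. Adding an integer-valued function to the target changes nothing. Coefficients can be reduced to $[0,1)$. Finally, if $P$ is within $\eps$ of $u$ modulo $1$ and $w$ is Boolean-valued, then $wP$ is within $\eps$ of $wu$ modulo $1$.

\paragraph{Tools.}
The first tool is Hoeffding's inequality~\cite{Hoe63} combined with a union bound over the inputs.

\begin{proposition}\label{prop:sample}
Let $A\ge1$ and $0<\eps<1$, and let $X$ be a random function from $\{0,1\}^n$ to $[-A,A]$. There are $O(nA^2/\eps^2)$ outcomes of $X$ whose average is within $\eps$ of $\E[X]$ at every point.
\end{proposition}

For $p=2$, the next lemma is Theorem 1 of Osaki and Mori~\cite{OM26}. Their argument works for all primes, and we include it to track the dependence on $p$.

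\begin{lemma}\label{lem:modp}
Let $p$ be prime, $A\ge1$ and $0<\eps<1/2$. Suppose $u(x)=\sum_{\lambda\in\Z_p^n}c_\lambda\,e(\lambda\cdot x/p)$ is real-valued and $\sum_\lambda|c_\lambda|\le A$. Then
\[\tdeg_\eps(u)=O\Big(p+p\,\frac{\log(nA/\eps)}{\log p}\Big).\]
\end{lemma}

\begin{proof}
Choose $\lambda$ with probability proportional to $|c_\lambda|$ and take real parts. This writes $u$ as the expectation of a random function that is bounded by $A$ and depends only on $\lambda\cdot x\bmod p$. By Proposition~\ref{prop:sample}, $u$ is within $\eps/2$ of a sum of $R=O(nA^2/\eps^2)$ functions of this kind. Let $k=\lceil\log_p(R/\eps)\rceil$, and round the values of each summand to multiples of $p^{-k}$. The total error is now at most $\eps$, and each summand has the form $\phi(\lambda\cdot x)/p^k$, where $\phi:\Z\to\Z$ has period $p$ and $\lambda\in\{0,\ldots,p-1\}^n$.

Let $\Delta\phi(y)=\phi(y+1)-\phi(y)$. On $p$-periodic functions we have $(1+\Delta)^p=1$, so $\Delta^p=p\,\Delta\, G(\Delta)$ for an integer polynomial $G$. By induction, $\Delta^{(p-1)k+1}=p^k\Delta\, G(\Delta)^k$. Newton's formula therefore gives, for all integers $y\ge0$,
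\[\phi(y)\equiv\sum_{j\le(p-1)k}\binom yj(\Delta^j\phi)(0)\pmod{p^k}.\]
So each summand equals, modulo $1$, a polynomial of degree at most $(p-1)k$.
\end{proof}

The other two tools are for $\CC^0$ circuits. A \emph{test of degree $D$} is a function $\one[P(x)\equiv0\pmod q]$, where $q\in\{2,3\}$ and $P$ is an integer polynomial of degree at most $D$.

\begin{lemma}[\cite{BBR94}]\label{lem:bbr}
Let $Y$ be a polynomial of degree $m$ with values in $\{0,\ldots,R-1\}$ on $\{0,1\}^n$, and let $v\in\{0,\ldots,R-1\}$, where $R\ge2$. Then $\one[Y(x)=v]$ is a product of $O(\log R)$ tests of degree $O(m\sqrt R)$.
\end{lemma}

\begin{proof}
Choose $2^a$ and $3^b$ in $[\sqrt R,3\sqrt R)$. Then $Y(x)=v$ if and only if the two numbers agree in their $a$ lowest binary digits and their $b$ lowest ternary digits. By Lucas' theorem, digit $i$ of $Y(x)$ in prime base $q$ is $\binom{Y(x)}{q^i}\bmod q$. This binomial coefficient is an integer-valued polynomial of degree at most $mq^i$.
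\end{proof}

The next lemma is implicit in~\cite[Section 3]{CW22}, and uses the linearization of~\cite{BIS90,CP19}.

\begin{lemma}\label{lem:depth3}
Suppose a Boolean function $f$ on $n\ge2$ bits is a sum of at most $2^L$ products, each of at most $L$ tests of degree $L$. Then $f$ has a $\MOD_5\circ\MOD_6\circ\MOD_5$ circuit of size $\exp(O(L\log n))$.
\end{lemma}

\begin{proof}
For a prime $q$ and $y\in\Z_q^k$, we have
\begin{equation}\label{eq:lin}
q^k\cdot\one[y=0]=\sum_{\lambda\in\Z_q^k}\big(\one[\lambda\cdot y=0]-\one[\lambda\cdot y=1]\big).
\end{equation}
In each product, apply \eqref{eq:lin} to the tests modulo $2$ and to the tests modulo $3$. A test $P\equiv0\pmod2$ times a test $Q\equiv0\pmod3$ equals $\one[3P+2Q\equiv0\pmod6]$. Since $2$ and $3$ are invertible modulo $5$, it follows that $f$ is congruent modulo $5$ to an integer combination of $2^{O(L)}$ indicators $\one[P\equiv0\pmod 6]$ with $\deg P\le L$.

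Next, apply \eqref{eq:lin} with $q=5$ and $y=(1-x_i)_{i\in S}$. This writes each monomial $\prod_{i\in S}x_i$, modulo $6$, as an integer combination of $2\cdot5^{|S|}$ $\MOD_5$ gates on the inputs. So each indicator is a $\MOD_6\circ\MOD_5$ circuit of size $\exp(O(L\log n))$. The output gate checks that $1+4f\equiv0\pmod5$.
\end{proof}

\section{Torus Polynomials for Symmetric Functions}\label{sec:torus}

This section proves our first result.

\begin{reminder}{Theorem~\ref{thm:torus}}
For every $f:\{0,\ldots,n\}\to\R$, we have $\tdeg_\eps(f(|x|))=O(n^{1/3}\log^{3/2}(n/\eps))$.
\end{reminder}

As a warm-up, we obtain a square-root bound from a single prime. It applies to a large class of functions, and we will need that generality in Section~\ref{sec:tc}.

Say that $u:\{0,1\}^n\to\mathbb C$ has \emph{character norm at most $A$} if $u(x)$ is a finite sum $\sum_jc_j\,e(\alpha_j\cdot x)$ with $\alpha_j\in\R^n$ and $\sum_j|c_j|\le A$. Such bounds add under sums and multiply under products. Two examples matter to us.
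\begin{itemize}
\item Suppose an integer linear form takes its values among $R$ consecutive integers. By Fourier inversion on $\Z_R$, every $[0,1]$-valued function of this form has character norm at most $R$.
\item A linear threshold function on $n\geq 2$ bits has character norm $O(n\log n)$. Indeed, it has integer weights of magnitude $2^{O(n\log n)}$~\cite{Mur71}, and the Fourier coefficients of an interval in $\Z_R$ have absolute sum $O(\log R)$.
\end{itemize}

Arbitrary frequencies can be moved onto a grid of spacing $1/q$, at a cost of only $1+O(1/q^2)$ per variable.

\begin{lemma}\label{lem:round}
Suppose $u$ has character norm at most $A$ and depends on at most $N$ variables. For every integer $q\ge2$, we can write $u(x)=\sum_{\lambda\in\Z_q^n}c_\lambda\,e(\lambda\cdot x/q)$ with $\sum_\lambda|c_\lambda|\le A\exp(2N/q^2)$.
\end{lemma}

\begin{proof}
Setting the irrelevant variables to $0$, we may assume that each character involves only $N$ variables. Consider one factor $e(\alpha z)$ with $z\in\{0,1\}$, and write $q\alpha=a+\tau$ with $a\in\Z$ and $0\le\tau<1$. Then
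\[e(\alpha z)=(1-\gamma)\,e(az/q)+\gamma\,e((a+1)z/q),\qquad\text{where }\gamma=\frac{e(\tau/q)-1}{e(1/q)-1}.\]
By concavity of the sine,
\[|1-\gamma|+|\gamma|=\frac{\sin(\pi(1-\tau)/q)+\sin(\pi\tau/q)}{\sin(\pi/q)}\le\frac1{\cos(\pi/(2q))}\le\exp(2/q^2).\]
Multiply these expansions over the $N$ variables.
\end{proof}

\begin{theorem}\label{thm:sqrt}
If $u:\{0,1\}^N\to\R$ has character norm at most $A$, where $A\ge1$, then for $0<\eps<1/2$,
\[\tdeg_\eps(u)=O\big(\sqrt{N\log(NA/\eps)}\big).\]
\end{theorem}

\begin{proof}
Let $h=\log(NA/\eps)$. If $h\ge N$, represent $u$ exactly with degree $N$. Otherwise, take a prime $p$ between $\sqrt{N/h}$ and $2\sqrt{N/h}$. Lemma~\ref{lem:round} writes $u$ using characters modulo $p$ with total weight at most $A\exp(2h)$. Lemma~\ref{lem:modp} then gives degree $O(ph)$.
\end{proof}

To go below the square root, we use many primes at once. The primes near $C$ can jointly interpolate on about $C^2$ points.

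\begin{lemma}\label{lem:window}
Let $\mathcal Q$ be a nonempty finite set of primes, and let $I$ be a set of at most $1+\sum_{p\in\mathcal Q}(p-1)$ consecutive integers. For every $\phi:I\to\R$ there are functions $g_p:\Z_p\to\R$ such that $\phi(t)=\sum_{p\in\mathcal Q}g_p(t\bmod p)$ for all $t\in I$.
\end{lemma}

\begin{proof}
Exactly $1+\sum_{p\in\mathcal Q}(p-1)$ complex numbers $\zeta$ satisfy $\zeta^p=1$ for some $p\in\mathcal Q$. By the Vandermonde determinant, the functions $t\mapsto\zeta^t$ span all complex functions on $I$. Expand $\phi$, group the terms by period, and take real parts.
\end{proof}

Outside $I$, the sum in Lemma~\ref{lem:window} is meaningless. We will therefore multiply it by a Boolean function that vanishes on \emph{every} input with weight outside $I$.

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
We may assume that $f$ takes values in $[0,1)$. Let $\ell=\log(n/\eps)$ and $C=\lceil Kn^{1/3}\ell^{1/2}\rceil$, where $K\ge2$ is an absolute constant to be chosen. We aim for degree $O(C\ell)$. If $C^2\ge n$, then Theorem~\ref{thm:sqrt} already gives degree $O(\sqrt{n\ell})=O(C\ell)$. So assume $C^2<n$.

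Write $E_T(x)=\one[|x|=T]$. Since $f(|x|)=\sum_Tf(T)E_T(x)$, it suffices to approximate $\theta E_T$ with error $\eps_1=\eps/(n+1)$, for each $T$ and each $\theta\in[0,1)$. All the errors $\eps_i$ below satisfy $\log(1/\eps_i)=O(\ell)$.

\medskip\noindent\emph{Step 1: Confining the weight to a window.}
Let $B=C^2$ and $b=\lceil n/B\rceil\le2n/B$. Fix a partition of the coordinates into $b$ blocks of size at most $B$, and apply a uniformly random permutation to obtain blocks $S_1,\ldots,S_b$. Set $\Lambda=\sqrt{B\ln(8b/\eps_1)/2}$, and define
\[z_i(x)=\one\Big[\,\Big|\sum_{j\in S_i}x_j-\frac Tn|S_i|\Big|\le\Lambda\Big],\qquad W(x)=\prod_{i=1}^bz_i(x).\]
For every partition, $W(x)=1$ implies that $|x|$ lies in the set $I$ of integers within $b\Lambda$ of $T$. Note that $b\Lambda=O(n\sqrt\ell/C)$, with a constant that does not depend on $K$.

Conversely, suppose $|x|=T$. Hoeffding's inequality for sampling without replacement~\cite{Hoe63} gives $\Pr[W(x)=0]\le2b\exp(-2\Lambda^2/B)=\eps_1/4$. By Proposition~\ref{prop:sample}, there are $R=O(n/\eps_1^2)$ outcomes $W_1,\ldots,W_R$ such that $\sum_r(\theta/R)E_TW_r$ is within $\eps_1/2$ of $\theta E_T$ everywhere. It now suffices to approximate $(\theta/R)E_TW$ with error $\eps_2=\eps_1/(2R)$, for one fixed partition.

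\medskip\noindent\emph{Step 2: Splitting among the primes.}
Let $\mathcal Q$ be the set of primes in $(C,2C]$. By Chebyshev's estimates, $|\mathcal Q|=\Omega(C/\log C)$, and hence $\sum_{p\in\mathcal Q}(p-1)=\Omega(C^2/\ell)$. As $C^3\ge K^3n\ell^{3/2}$, this sum is at least $2b\Lambda$ when $K$ is large enough. Apply Lemma~\ref{lem:window} to $\phi(t)=(\theta/R)\one[t=T]$ on $I$. Since $W$ vanishes whenever $|x|\notin I$, the identity
\[(\theta/R)\,E_T(x)W(x)=\sum_{p\in\mathcal Q}\ \sum_{a\in\Z_p}g_p(a)\cdot\one[|x|\equiv a\ (\mathrm{mod}\ p)]\cdot W(x)\]
holds for every $x$. The numbers $g_p(a)$ may be huge. However, they multiply Boolean functions, so modulo $1$ we may reduce each of them to $[0,1)$. There are at most $2C^2\le2n$ terms. It remains to approximate a single term with error $\eps_3=\eps_2/(2n)$.

\medskip\noindent\emph{Step 3: Approximating one term.}
Fix $p$ and $a$, and first regard $z_1,\ldots,z_b$ as independent Boolean variables. We have $\prod_iz_i=\prod_i(1-e(z_i/2))/2$, whose expansion has total weight $1$. So Lemma~\ref{lem:modp}, with the prime $2$, gives a polynomial $Q(z)$ of degree $D=O(\ell)$ that is within $\eps_3/2$ of $g_p(a)\prod_iz_i$ modulo $1$. Take its coefficients in $[0,1)$. Our term is then within $\eps_3/2$, modulo $1$, of the real function
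\[u(x)=\one[|x|\equiv a\ (\mathrm{mod}\ p)]\cdot Q(z_1(x),\ldots,z_b(x)).\]

As a function of $x$, each monomial of $Q$ depends on at most $DB$ variables, and has character norm at most $(B+1)^D$. Since $p^2>B$, Lemma~\ref{lem:round} expresses it using characters modulo $p$ with total weight at most $(B+1)^D\exp(2D)$. There are at most $(b+1)^D$ monomials. The remaining factor of $u$ equals $\frac1p\sum_{j\in\Z_p}e(j(|x|-a)/p)$, which uses characters modulo the same prime and has total weight $1$.

Thus $u$ is a combination of characters modulo $p$ with total weight $n^{O(\ell)}$. Since $n^{1/3}<p\le2C$, Lemma~\ref{lem:modp} gives
\[\tdeg_{\eps_3/2}(u)=O\Big(p+p\,\frac{\ell\log n}{\log p}\Big)=O(C\ell).\qedhere\]
\end{proof}

The polynomial is not symmetric, because it depends on the sampled partitions and characters. So there is no conflict with the lower bounds for symmetric polynomials in~\cite{BHLR19,KV26}.

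\section{SYM of AND Circuits for TC0}\label{sec:tc}

We now turn to circuits with several layers.

\begin{reminder}{Theorem~\ref{thm:tc}}
Depth-$c$ circuits with $N$ inputs and symmetric gates in total, and fan-in at most $N$, have $\SYM\circ\AND$ circuits of size $\exp(O(N^{1-(8/3)2^{-c}}\log^{5/2}N))$. With linear threshold gates allowed, the size is $\exp(O(N^{1-2^{-c}}\log^2N))$.
\end{reminder}

We remove layers from the top down, as in~\cite{BT94,CP19,OM26}. The new point is that a product of $D$ gates has character norm only $N^{O(D)}$, so Theorem~\ref{thm:sqrt} can be applied to a whole layer at once.

\begin{lemma}\label{lem:layers}
Let $C$ be a depth-$c$ circuit with at most $N$ inputs and gates in total, whose gates are symmetric or linear threshold functions of fan-in at most $N$. Let $\theta\in\R$, $0<\eps<1/2$ and $\ell=\log(N/\eps)$. Then $\tdeg_\eps(\theta C)=O(N^{1-2^{-c}}\ell)$. If the output gate is symmetric, then $\tdeg_\eps(\theta C)=O(N^{1-(4/3)2^{-c}}\ell^{3/2})$.
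\end{lemma}

\begin{proof}
Assume $\theta\in[0,1)$. Let $V_j$ be the set of inputs and gates that have depth at most $c-j$, so that $V_c$ is the set of inputs. Regard the members of $V_j$ as independent Boolean variables. Each member of $V_j$ is a function of $V_{j+1}$, since it either belongs to $V_{j+1}$ or is a gate reading $V_{j+1}$. By the two examples in Section~\ref{sec:torus}, this function has character norm $N^{O(1)}$.

We construct polynomials $P_j$ in the variables $V_j$, of degree at most $D_j$ (where $D_j\ge1$), losing $\eps/c$ in error at each step. Note that $c\le N$, so $\log(Nc/\eps)\le2\ell$. The polynomial $P_1$ approximates $\theta$ times the output gate. Theorem~\ref{thm:sqrt} gives $D_1=O(\sqrt{N\ell})$. If the gate is symmetric, Theorem~\ref{thm:torus} gives $D_1=O(N^{1/3}\ell^{3/2})$.

Given $P_j$, reduce its coefficients to $[0,1)$, and replace each variable by the corresponding Boolean function of $V_{j+1}$. The result is a real function of at most $N$ variables, with character norm $N^{O(D_j)}$. Theorem~\ref{thm:sqrt} approximates it by a polynomial $P_{j+1}$ with $D_{j+1}\le K\sqrt{N\ell D_j}$, for an absolute constant $K$. Therefore
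\[D_c\le K^2(N\ell)^{1-2^{1-c}}D_1^{\,2^{1-c}},\]
and both bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tc}]
Suppose all gates are symmetric, and let $y(x)\in\{0,\ldots,N\}$ be the number of ones entering the output gate. Apply Lemma~\ref{lem:layers} to each input of that gate, with depth $c-1$, $\theta=1/(N+1)$ and error $1/(8N(N+1))$. Adding the results gives a polynomial $P$ that is within $1/(8(N+1))$ of $y(x)/(N+1)$ modulo $1$. Its degree is $D=O(N^{1-(8/3)2^{-c}}\log^{3/2}N)$.

Reduce the coefficients of $P$ to $[0,1)$, and round them down to multiples of $1/M$, where $M=8(N+1)^{D+1}$. We obtain $Z(x)/M$, where $Z(x)$ counts the satisfied members of a list of at most $M(N+1)^D$ ANDs. Modulo $1$, the number $Z(x)/M$ is within $1/(4(N+1))$ of $y(x)/(N+1)$. Hence $Z(x)$ determines $y(x)$, and therefore $C(x)$. This is a $\SYM\circ\AND$ circuit of size $\exp(O(D\log N))$.

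If linear threshold gates are present, argue in the same way with $y(x)=C(x)$, using the first bound of Lemma~\ref{lem:layers} at depth $c$.
\end{proof}

\section{CC0 Circuits for Formulas}\label{sec:formula}

Our last goal is the following.

\begin{reminder}{Theorem~\ref{thm:formula}}
Formulas of size $s$ over a fixed alphabet have $\MOD_5\circ\MOD_6\circ\MOD_5$ circuits of size $\exp(O(s^{1/2-\delta}))$.
\end{reminder}

Constants in this section may depend on the alphabet. We first rebalance the formula, using standard tree contraction~\cite{MR85}. A \emph{balanced formula over $\Gamma$} is a tree of $\Gamma$-valued nodes with the following properties. Each leaf is a function of one input bit. Each gate is a function of at most five children, and each child has at most half as many leaves as the gate.

\begin{lemma}\label{lem:balance}
The value of a size-$s$ formula over $\Sigma$ is determined by the value of a balanced formula with $s$ leaves over $\Gamma=\Sigma^\Sigma$.
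\end{lemma}

\begin{proof}
A \emph{context} is a formula in which at most one leaf has been replaced by a hole. Its size counts the other leaves. Its value on an input is the map in $\Gamma$ that sends the value of the hole to the value of the root; without a hole, this map is constant. We show that the value of a context of size $n\ge2$ is a function of the values of at most five contexts, which partition its leaves and have size at most $n/2$ each. The lemma follows by recursion, omitting pieces of size $0$.

If there is no hole, take the lowest node of size more than $n/2$. It is a gate. The three pieces are its two children and the context obtained by replacing it with a hole.

If there is a hole, take the lowest node $v$ of size more than $n/2$ on the path from the root to the hole. The context above $v$, and the child of $v$ that contains the hole, both have size at most $n/2$. The other child of $v$ has no hole. If its size exceeds $n/2$, split it into three pieces as before.
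\end{proof}

For a balanced formula $T$ and $m\ge1$, let $\cut(T,m)$ be the set of maximal subformulas with at most $m$ leaves. They partition the leaves of $T$, and their values determine the value of $T$.

\begin{proposition}\label{prop:cut}
If $T$ has at most $Bm$ leaves, where $B\ge1$, then $|\cut(T,m)|\le10B$.
\end{proposition}

\begin{proof}
The nodes with a number of leaves in $(2^im,2^{i+1}m]$ root disjoint subtrees, so there are at most $B/2^i$ of them. Hence at most $2B$ nodes have more than $m$ leaves. Each member of the cut is either $T$ itself or a child of such a node.
\end{proof}

\subsection{Probabilistic Polynomials for Formulas}

A \emph{$(d,\eta)$-representation} of $T$ is a random tuple $(P_a)_{a\in\Gamma}$ of integer polynomials of degree at most $d$ with the following property. For each $x$, with probability at least $1-\eta$, we have $P_a(x)=\one[T(x)=a]$ for all $a$.

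The multilinear polynomial for MAJORITY on an odd number of inputs equals $v\in\{0,1\}$ whenever most of its arguments equal $v$, regardless of the other arguments. So we can reduce the error of a representation by majority vote, even though incorrect values need not be Boolean.

The basic saving is the following. Set $\gamma=1/(2|\Gamma|)$.

\begin{lemma}\label{lem:trunc}
Let $\Phi:\Gamma^k\to\Gamma$, $0<\eta<1$ and $0<d_1,\ldots,d_k\le\mu$. There is a random tuple $(\Phi_a)_{a\in\Gamma}$ of integer combinations of products $\prod_{i\in S}\one[y_i=a_i]$, using only sets $S$ with
\[\sum_{i\in S}d_i\le(1-\gamma)\sum_{i=1}^kd_i+\mu\ln(1/\eta),\]
such that for each $y$, with probability at least $1-\eta$, we have $\Phi_a(y)=\one[\Phi(y)=a]$ for all $a$.
\end{lemma}

\begin{proof}
Choose $r\in\Gamma^k$ uniformly. Write $\one[\Phi(y)=a]$ as a sum of products of indicators, and replace each $\one[y_i=r_i]$ by $1-\sum_{a'\ne r_i}\one[y_i=a']$. After expanding, a product indexed by $S$ vanishes at $y$ unless $y_i\ne r_i$ for all $i\in S$. Let $\Phi_a$ consist of the products whose sets $S$ obey the stated bound.

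Let $X=\sum_{i:\,y_i=r_i}d_i$. Every discarded product vanishes at $y$ if $X\ge\gamma\sum_id_i-\mu\ln(1/\eta)$. Since $1-\exp(-u)\ge u/2$ for $u\in[0,1]$, we have $\E[\exp(-X/\mu)]\le\exp(-\gamma\sum_id_i/\mu)$. By Markov's inequality, the condition on $X$ fails with probability at most $\eta$.
\end{proof}

One application saves less than a majority vote costs. So we apply the lemma at many scales before each vote.

\begin{lemma}\label{lem:pdeg}
There is a $\beta<1$ such that, for $0<\eta<1/2$, every balanced formula over $\Gamma$ with $n$ leaves has an $(O(n^\beta\log(1/\eta)),\eta)$-representation.
\end{lemma}

\begin{proof}
Choose $J$ with $10(1-\gamma)^J\le1/20$. Then choose an integer $b\ge1200$ with $3J^2\,10^J(\ln b)/b\le1/20$. Let $B=b^J$ and $\eta_0=B^{-3}$. We prove the following statement.
\begin{quote}
If all balanced formulas with at most $m$ leaves have $(D,\eta_0)$-representations, then all those with at most $Bm$ leaves have $(BD/3,\eta_0)$-representations.
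\end{quote}
A single leaf is represented exactly with degree $1$. So the statement gives degree $O(n^\beta)$ at error $\eta_0$, with $\beta=1-\log_B3$. A majority vote over $O(\log(1/\eta))$ independent copies then proves the lemma.

Let $T$ have at most $Bm$ leaves, and let $\mathcal P_j=\cut(T,b^jm)$ for $0\le j\le J$. Then $\mathcal P_J=\{T\}$. By Proposition~\ref{prop:cut}, $|\mathcal P_j|\le10b^{J-j}$, and each $U\in\mathcal P_{j+1}$ is a function of at most $10b$ members of $\mathcal P_j$, namely $\cut(U,b^jm)$. These sets partition $\mathcal P_j$.

We assign polynomials and a degree bound to every member of every level. At level $0$, use the given representations, with bound $D$. For $U\in\mathcal P_{j+1}$, let $d_1,\ldots,d_k$ be the bounds of its parts. Apply Lemma~\ref{lem:trunc} with $\mu=(10b)^jD$ and error $\eta_0$, and substitute the polynomials of the parts for the indicators. The degree bound of $U$ is the smaller of $\sum_id_i$ and $(1-\gamma)\sum_id_i+\mu\ln(1/\eta_0)$. The first option shows inductively that all bounds at level $j$ are at most $(10b)^jD$, as Lemma~\ref{lem:trunc} requires.

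Let $\sigma_j$ be the sum of the bounds at level $j$. Then $\sigma_0\le10BD$, and
\[\sigma_{j+1}\le(1-\gamma)\sigma_j+10b^{J-j-1}(10b)^jD\ln(1/\eta_0)=(1-\gamma)\sigma_j+10^{j+1}BD\cdot\frac{3J\ln b}{b}.\]
By the choice of $J$ and $b$, we get $\sigma_J\le BD/10$.

Fix $x$. The polynomials for $T$ are correct at $x$ if every level-$0$ representation is correct at $x$, and every truncation is correct at the true values of its parts. These are at most $\sum_j|\mathcal P_j|\le20B$ events, each failing with probability at most $\eta_0$. So the error is at most $20/B^2$. The majority of three independent copies has degree at most $3BD/10\le BD/3$, and error at most $3(20/B^2)^2\le\eta_0$.
\end{proof}

Theorem~\ref{thm:pdeg} follows from Lemmas~\ref{lem:balance} and~\ref{lem:pdeg}, by adding the polynomials $P_a$ over the accepting values $a$.

\subsection{Removing the Error}

A $\MOD_5$ output gate cannot simply take a majority vote over random polynomials. Instead, we let the circuit find a correct choice by the method of conditional expectations. Whether a polynomial errs on a small subformula depends on few input bits, so the number of errors is itself a low-degree polynomial. Lemma~\ref{lem:bbr} lets us check this number cheaply, and this is where the composite modulus is used.

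We may assume $\beta\ge1/2$. Set $\kappa=(1-\beta)/3\le1/6$.

\begin{lemma}\label{lem:block}
Let $U$ be a balanced formula over $\Gamma$ with at most $M$ leaves, where $M\ge2$, and let $a\in\Gamma$. Then $\one[U(x)=a]$ is a sum of $\exp(O(\log^2M))$ products, each of $O(\log^2M)$ tests of degree $O(M^{1-\kappa}\log M)$.
\end{lemma}

\begin{proof}
Let $m=\lceil M^{1/3}\rceil$ and $\cut(U,m)=\{V_1,\ldots,V_k\}$, so that $k\le10M/m$. Write $U=\Phi(V_1,\ldots,V_k)$. By Lemma~\ref{lem:pdeg}, each $V_i$ has a $(d,1/(8k))$-representation with $d=O(m^\beta\log M)$. We may assume that it involves only the at most $m$ variables read by $V_i$.

Let $R=2^\rho$ be the least power of two with $R\ge k(m+1)$, so $R=O(M)$. Draw $R$ independent samples $(P_{i,r,a'})_{a'\in\Gamma}$, $r\in\{1,\ldots,R\}$, from the representation of $V_i$. For a fixed assignment to the variables of $V_i$, the Chernoff bound shows that $R/k$ or more samples err with probability at most $2^{-R/k}<2^{-m}$. So we can fix the samples in such a way that, for every $i$ and every $x$, fewer than $R/k$ of them err.

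For $I\subseteq\{1,\ldots,R\}$, let $F_I(x)$ be the number of pairs $(i,r)$ with $r\in I$ such that sample $r$ for $V_i$ errs on $x$. This is a sum of Boolean functions of at most $m$ variables each. Thus $F_I$ is a polynomial of degree at most $m$, with values in $\{0,\ldots,R-1\}$.

Consider the following search on input $x$. Start from $I_0=\{1,\ldots,R\}$. In step $j=0,\ldots,\rho-1$, let $L_j$ be the left half of the interval $I_j$, and record $v_j=F_{L_j}(x)$. If $v_j<|L_j|$, let $I_{j+1}=L_j$; otherwise let $I_{j+1}=I_j\setminus L_j$. The invariant $F_{I_j}(x)<|I_j|$ is preserved. So the search ends at a singleton $\{r\}$ with $F_{\{r\}}(x)=0$. For this $r$, all $k$ samples are correct on $x$, and hence
\[Q_r(x):=\sum_{y\in\Phi^{-1}(a)}\ \prod_{i=1}^kP_{i,r,y_i}(x)\]
equals $\one[U(x)=a]$.

Every vector $v\in\{0,\ldots,R-1\}^\rho$ determines intervals $L_j(v)$ and an index $r(v)$ by the same rule. For each $x$, exactly one $v$ satisfies $F_{L_j(v)}(x)=v_j$ for all $j$, namely the one recorded by the search. Therefore
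\[\one[U(x)=a]=\sum_v\one\big[Q_{r(v)}(x)\equiv1\ (\mathrm{mod}\ 2)\big]\prod_{j=0}^{\rho-1}\one\big[F_{L_j(v)}(x)=v_j\big].\]
There are $R^\rho=\exp(O(\log^2M))$ summands. The first factor is a test of degree $kd=O(M^{1-\kappa}\log M)$. By Lemma~\ref{lem:bbr}, each other factor is a product of $O(\log M)$ tests of degree $O(m\sqrt R)=O(M^{5/6})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Let $f$ have a formula of size $s\ge2$; in particular, $f$ depends on at most $s$ variables. Let $T$ be the balanced formula from Lemma~\ref{lem:balance}. Set $M=\lceil s^{1/(2-\kappa)}\rceil$ and $\cut(T,M)=\{U_1,\ldots,U_t\}$, so that $t\le10s/M$. Then
\[f(x)=\sum_{(a_1,\ldots,a_t)}\ \prod_{i=1}^t\one[U_i(x)=a_i],\]
where the sum ranges over the tuples in $\Gamma^t$ that lead to acceptance. Expand each factor by Lemma~\ref{lem:block}. This writes $f$ as a sum of $\exp(O(t\log^2s))$ products, each of $O(t\log^2s)$ tests of degree $O(M^{1-\kappa}\log s)$.

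Both $t$ and $M^{1-\kappa}$ are $O(s^{(1-\kappa)/(2-\kappa)})$, and $(1-\kappa)/(2-\kappa)\le1/2-\kappa/4$. By Lemma~\ref{lem:depth3}, $f$ has a $\MOD_5\circ\MOD_6\circ\MOD_5$ circuit of size $\exp(O(s^{1/2-\kappa/4}\log^3s))$. Take $\delta=\kappa/5$.
\end{proof}

\section{Conclusion}

The square root is the right exponent for MAJORITY over any one field, and for formulas in depth-three $\AC^0$. Both bounds can be beaten once several primes work together. The torus polynomial approach to $\ACC^0$ lower bounds remains viable, since a superpolylogarithmic degree bound would suffice. But any method for it must fail beyond degree $\tilde O(n^{1/3})$ on symmetric functions.

The main question left is whether the exponent $1/3$ can be lowered. By Theorem~\ref{thm:reduction}, lowering it to zero would refute the $\SYM\circ\AND$ Hypothesis. For formulas, we would like to know the best $\beta$ in Theorem~\ref{thm:pdeg}, and whether a larger modulus can bring the depth-three size down to $2^{s^\eps}$. Finally, the saving in Lemma~\ref{lem:trunc} shrinks as the alphabet grows. Improving the depth-three simulation of computations with growing space seems to need another idea.

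\appendix

\section{Proof of Theorem~\ref{thm:reduction}}\label{sec:reduction}

\begin{reminder}{Theorem~\ref{thm:reduction}}
If for every $\delta>0$ there is a $K$ such that $\tdeg_\eps(\theta\cdot\MAJ_n)\le Kn^\delta\log^K(1/\eps)$ for all $n$, $\theta$ and $\eps$, then Hypothesis~\ref{hyp} is false.
\end{reminder}

We use the assumption to strengthen Theorem~\ref{thm:sqrt}, and then repeat the argument of Section~\ref{sec:tc}. Fix $\delta>0$ and the corresponding $K\ge1$.

Consider a linear form whose coefficients are nonnegative integers with sum at most $R$. Every real function of this form is a real combination of $R+1$ thresholds of it. Each threshold is a MAJORITY on $O(R)$ inputs, after repeating variables and padding with constants. So the function has an $\eps$-approximation of degree $O(R^\delta\log^K((R+1)/\eps))$.

Now let $u:\{0,1\}^N\to\R$ have character norm at most $A$, where $A\ge1$. Apply Lemma~\ref{lem:round} with $q=\lceil\sqrt N\rceil+1$, and sample as in the proof of Lemma~\ref{lem:modp}. This shows that $u$ is within $\eps/2$ of a sum of $O(NA^2/\eps^2)$ functions of linear forms as above, with $R=qN=O(N^2)$. Hence
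\[\tdeg_\eps(u)=O\big(N^{2\delta}\log^K(NA/\eps)\big).\]

Use this bound in place of Theorem~\ref{thm:sqrt} in the proof of Lemma~\ref{lem:layers}, with constant depth $c$ and error $N^{-O(1)}$. Starting from $D_0=1$, the degrees satisfy $D_{j+1}=O(N^{2\delta}(D_j\log N)^K)$, and we may choose a different $\delta$ for each layer.

We claim that for every $j\le c$ and every $\tau>0$, the choices can be made so that $D_j=O(N^\tau)$. This is clear for $j=0$. For the step, take $\delta=\tau/4$ in layer $j+1$, let $K$ be the corresponding constant, and apply the claim for $j$ with $\tau/(4K)$. Then $D_{j+1}=O(N^{3\tau/4}\log^KN)=O(N^\tau)$.

The rounding in the proof of Theorem~\ref{thm:tc} now gives $\SYM\circ\AND$ circuits of size $\exp(O(N^\tau\log N))$, for every constant depth and every $\tau>0$. Taking $N=\tilde O(n)$ and $\tau<1/k$ contradicts Hypothesis~\ref{hyp} for every $c$ and $k$. \qed

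\end{document}
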